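\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amsmath,amssymb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gen}{gen}
\let\phi\varphi
\def\Cinf{{\mathbb C}_\infty}
\def\Fq{{\mathbb F}_q}
\def\BA{{\mathbb A}}\def\BF{{\mathbb F}}\def\BL{{\mathbb L}}\def\BZ{{\mathbb Z}}
\def\Fa{{\mathfrak a}}\def\Fb{{\mathfrak b}}\def\Fc{{\mathfrak c}}\def\Fm{{\mathfrak m}}
\def\Fp{{\mathfrak p}}\def\Fr{{\mathfrak q}}\def\FP{{\mathfrak P}}
\def\CB{{\cal B}}\def\CC{{\cal C}}\def\CF{{\cal F}}\def\CK{{\cal K}}\def\CN{{\cal N}}
\def\CO{{\cal O}}\def\CS{{\cal S}}\def\CT{{\cal T}}\def\CV{{\cal V}}\def\CY{{\cal Y}}
\def\spc{{\rm sp}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
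\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}
\newenvironment{Proofof}[1]{\noindent{\bf Proof of #1.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\title{Counting special subvarieties of Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantitative form of the Andr\'e-Oort conjecture for Drinfeld modular varieties, in every rank and characteristic. Let $X$ be a subvariety of the moduli space of rank $r$ Drinfeld modules, given by equations of degree at most $\delta$ over an extension of degree $D$ of the base field. Then $X$ has at most $c\,\delta^{r-1}(\log\delta D)^{\kappa}$ maximal special subvarieties, where $c$ and $\kappa$ are computable. The exponent $r-1$ is optimal. We also give a bound which is polynomial in $\delta$ and independent of the field of definition. No separability hypothesis is made on the CM fields, so Breuer's conjecture follows in full.
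\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification: 11G09, 14G35.}

\section{Introduction}

\subsection{The Andr\'e-Oort conjecture}

A subvariety $X$ of a Shimura variety contains only finitely many maximal special subvarieties. This is the Andr\'e-Oort conjecture, and one may ask for it with three degrees of precision.

{\bf (A)} Finiteness. The method of Edixhoven and Yafaev \cite{EY}, which compares Galois orbits with Hecke correspondences, led to a proof under the Generalised Riemann Hypothesis by Klingler, Ullmo and Yafaev, see \cite{KY}. An unconditional proof is due to Pila, Shankar and Tsimerman \cite{PST}.

{\bf (B)} Effective and optimal bounds. The model is the case of torsion cosets in an $n$-dimensional torus. There Amoroso and Viada \cite{AV} and Mart\'{\i}nez \cite{Martinez} obtained bounds with the optimal exponent $n$ in the degree of the equations of $X$. For effective results in products of modular curves, see \cite{Fowler} and its references.

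{\bf (C)} Uniformity. By Scanlon's argument \cite{Scanlon}, finiteness for all powers of the ambient variety gives a bound which does not depend on the coefficients of the equations. It does not say how this bound grows with the degree.

\subsection{Characteristic $p$}

Breuer \cite{Breuer} formulated the analogue of (A) for Drinfeld modular varieties. He proved it for curves, and for sets of CM points with prescribed behaviour at one prime. His proof for curves is effective in terms of the degree, the field of definition, and an ideal which depends on the monodromy of the curve. Hubschmid \cite{Hubschmid} proved the conjecture for CM points whose CM fields are separable over the base field, and thus whenever $p$ does not divide the rank. Products of Drinfeld modular curves in odd characteristic were treated by Breuer \cite{BreuerTrans}, and by another method by Binyamini, Novikov and Saettone \cite{BNS1,BNS2}.

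This paper addresses (B) and (C) in all ranks, and obtains (A) without restriction as a corollary. Suppose that $X$ is given by equations of degree $\delta$ in a Drinfeld modular variety of dimension $r-1$. Our first result bounds the number of maximal special subvarieties of $X$ by $\delta^{r-1}$, up to a power of a logarithm. The degree of the field of definition appears only inside this logarithm, and the power of $\delta$ cannot be lowered. Our second result removes the field of definition altogether, at the price of a larger power of $\delta$. The full statements are in \S\ref{MainSect}. We expect the bound $O(\delta^{r-1})$ to hold for arbitrary coefficients, but we do not prove this.

We follow Edixhoven and Yafaev in intersecting $X$ with its Hecke images. The usual difficulty is that a subvariety which is stable under the Hecke correspondence $T_\Fp$ need not be special. Hubschmid, following \cite{KY}, overcomes it by using Hecke elements which generate unbounded groups. As he explains, purely inseparable CM points do not provide such elements. Our main new tool, Theorem \ref{criterion}, says that a subvariety $Z$ of positive dimension which is stable under more than $\log_2(r\deg Z)$ of the $T_\Fp$ is special. The reason is that $Z$ has at most $\deg Z$ boundary divisors, so that some product of the correspondences fixes one of them, and this produces an unbounded element.

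The optimal exponent then comes from estimates for Hilbert functions, in the manner of \cite{AV,Martinez}. For uniformity we pass to a high power of the moduli space, as in \cite{Scanlon}, and use this to replace CM points of very large complexity by generic points of special subvarieties of small complexity.

\subsection{Layout}

Section \ref{Section2} fixes our conventions on degrees, Hecke correspondences and complex multiplication. Section \ref{Section3} defines special subvarieties, states the main results, and compares the complexity of a special subvariety with its degree. The criterion for being special is proved in Section \ref{Section4}. Section \ref{Section5} constructs auxiliary hypersurfaces, and Section \ref{Section6} completes the proofs.

\subsection{Notation and conventions}

Subvarieties are closed and reduced, and are taken over $\Cinf$. For background on Drinfeld modules see \cite{Drinfeld,Goss}.
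\begin{itemize}
\item $K$ is a global function field of characteristic $p$ with constant field $\Fq$, and $A$ is its ring of functions regular outside a place $\infty$. We write $|\Fp|=|A/\Fp|$.
\item $\Cinf$ is the completed algebraic closure of $K_\infty$, and $\bar K$ is the algebraic closure of $K$ in it.
\item $T\in A$ is a fixed non-constant element, and the absolute value of $\Cinf$ satisfies $|T|=q$.
\item $r\geq2$ is an integer, and $R:=r\,[K:\Fq(T)]$.
\item A finite extension $K'\subset\Cinf$ of $K$ is {\em imaginary} if it has one place above $\infty$. Its genus is $\gen(K')$, and $A'$ is the integral closure of $A$ in $K'$.
\item Logarithms are to base $2$.
\item The constants $c,c_0,c_1$ and those implied by $\ll$ are computable and, unless stated otherwise, depend only on $q$ and $R$. The value of $c$ may change from line to line.
\end{itemize}

\section{Drinfeld modular varieties}\label{Section2}

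\subsection{Cones and degrees}

Let $M:=M_A^r(1)_{\Cinf}$ be the coarse moduli space of Drinfeld $A$-modules of rank $r$. Its points are the homothety classes of $A$-lattices of rank $r$ in $\Cinf$. We identify a lattice with the coefficient vector $g=(g_1,\ldots,g_R)$ of the associated Drinfeld module,
\[
\phi_T=T+g_1\tau+\cdots+g_R\tau^R,\qquad g_R\neq0 .
\]
Homotheties act on $g_i$ with {\em weight} $q^i-1$. In this way $M$ becomes a closed subset of $M^R_{\Fq[T]}(1)_{\Cinf}$, see \cite[Lemma 3.1 and Proposition 3.2]{Breuer}.

Let $X\subset M^k$ be a subvariety. Its {\em cone} $\tilde X\subset\BA^{Rk}$ is the set of all tuples of lattices representing points of $X$. We write $\deg X$ for the sum of the degrees of the components of the closure of $\tilde X$. Given an integer $\delta\geq2$, we say that $X$ is {\em cut out in degree $\delta$} if $\tilde X$ is the zero set, in $\{g_R\neq0\}^k$, of a family of polynomials of degree at most $\delta$. This always holds with $\delta=\max(2,\deg X)$. We put
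\[
\deg_\delta(X):=\sum_Z\deg(Z)\,\delta^{\dim Z},
\]
where $Z$ runs through the irreducible components of $X$. If $X$ is cut out in degree $\delta$, then B\'ezout's Theorem gives
\begin{equation}\label{bezout}
\deg_\delta(X)\leq\deg(M)^k\,\delta^{(r-1)k}.
\end{equation}
Note that $\deg M=1$ when $A=\Fq[T]$.

Degrees are best compared through a weighted variant. Let $Z$ be a closed irreducible homogeneous subvariety of dimension $d$ in an affine space whose coordinates have weights between $1$ and $q^R$. The polynomials of weight at most $\nu$ restrict to a space of functions on $Z$ whose dimension is asymptotic to $e(Z)\nu^d/d!$, for some $e(Z)>0$. Comparing weights with degrees, and taking ranks of graded modules, we find
\begin{equation}\label{mult}
e(Z)\leq\deg Z\leq q^{Rd}e(Z),\qquad e(Z')=n\,e(Z),
\end{equation}
whenever $Z'\to Z$ is a finite surjection of degree $n$ which respects weights.

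\subsection{Hecke correspondences}\label{HeckeSect}

For the rest of Section \ref{Section2} let $A=\Fq[T]$, so that $R=r$. Let $\phi$ be a Drinfeld module with coefficient vector $g$ over an algebraically closed extension of $K$. For a finite $A$-submodule $H$ of its torsion, put
\[
u_H(X):=X\prod_{0\neq\lambda\in H}(1-X/\lambda).
\]
This is an isogeny $\phi\to\phi/H$ with derivative $1$. We write $g^H$ for the coefficient vector of $\phi/H$. Over $\Cinf$, these isogenies correspond to inclusions of lattices.

\begin{Lem}\label{integral}
The inverses of the non-zero torsion points, the coefficients of $u_H$ and the entries of $g^H$ are integral over $K[g]$. The entries of $g$ are integral over $K[g^H]$.
\end{Lem}

\begin{Proof}
For $0\neq a\in A$, the polynomial $\phi_a(X)/X$ has coefficients in $K[g]$ and constant term $a\in K^\times$, so the inverses of its roots are integral. The relation $u_H\phi_T=(\phi/H)_Tu_H$ expresses $g^H$ polynomially in these and $g$. If $H\subset\phi[a]$, then $\phi/\phi[a]$ is a quotient of $\phi/H$, and its coefficients are $a^{q^i-1}g_i$.
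\end{Proof}

For a non-zero prime $\Fp\subset A$, let $T_\Fp$ be the correspondence on $M^k$ which divides every coordinate by a submodule isomorphic to $A/\Fp$. The number of $k$-tuples $H$ of such submodules is
\[
t_\Fp=\Big(\frac{|\Fp|^r-1}{|\Fp|-1}\Big)^k\leq(2|\Fp|^{r-1})^k .
\]
The variety of pairs $(g,H)$ is finite \'etale of degree $t_\Fp$ over $\tilde M^k$, both via $g$ and via $g^H$. For a polynomial $\Phi(g,g')$, the norm $\prod_H\Phi(g,g^H)$ is a rational function of $g$ which is integral over $\Cinf[g]$. Hence it is a polynomial, and counting weights gives
\begin{equation}\label{norm}
\deg\prod_H\Phi(g,g^H)\leq q^rt_\Fp\deg\Phi .
\end{equation}

\begin{Def}{\em
Let $\sigma\in\Aut(\Cinf/K)$. An irreducible subvariety $Z\subset M^k$ is {\em $(\Fp,\sigma)$-stable} if $Z^\sigma\subset T_\Fp(Z)$.}
\end{Def}

As $T_\Fp$ is finite in both directions and $\dim Z^\sigma=\dim Z$, this is equivalent to $T_\Fp(z)$ meeting $Z^\sigma$ for every $z\in Z$.

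\subsection{Complex multiplication}\label{CMsect}

Let $E/K$ be imaginary of degree $r$, with ring of integers $\CO_E$. Let $\Lambda\subset E$ be a lattice with endomorphism ring $\CO$, of conductor $\Fc$, and let $x\in M$ be the corresponding CM point. The group $\Aut(\Cinf/E)$ acts on such points through the reciprocity map and the action of the finite id\`eles of $E$ on lattices \cite[\S8]{Drinfeld}, \cite{Hayes}. So $x$ has $|\Pic(\CO)|$ conjugates over $E$. By \cite[Proposition 2.3]{Breuer},
\begin{equation}\label{classnumber}
\gen(E)+\log|\Fc|\ll\log(2|\Pic(\CO)|).
\end{equation}
This estimate holds for orders in imaginary extensions of any degree at most $r$.

For every $\Fp$, choose a place of $\bar K$ above $\Fp$ and an element $\sigma_\Fp\in\Aut(\Cinf/K)$ which restricts to an arithmetic Frobenius at this place. We say that $\Fp$ {\em splits} in a finite extension of $K$ if it splits completely in the maximal separable subextension. Suppose that $\Fp$ splits in $E$. Then $\sigma_\Fp$ fixes $E$, and is a Frobenius at a prime $\FP$ with $\CO_E/\FP=A/\Fp$. If moreover the localisation $\Lambda_{(\Fp)}$ is an $\CO_E$-module, then $\sigma_\Fp$ replaces it by $\FP^{-1}\Lambda_{(\Fp)}$ and leaves the other localisations unchanged. In that case
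\begin{equation}\label{frobenius}
\sigma_\Fp(x)\in T_\Fp(x).
\end{equation}

\section{Special subvarieties}\label{Section3}

\subsection{Definitions}

Here $A$ is arbitrary. A {\em datum} on $\{1,\ldots,k\}$ consists of a partition of this set into {\em blocks}, together with the following for each block: a divisor $s$ of $r$, an imaginary extension $K'/K$ of degree $r/s$, and for every $j$ in the block an $A$-module $\Lambda_j$ and an element $0\neq a_j\in A$ with
\[
a_jA'^s\subset\Lambda_j\subset A'^s .
\]
Any finite family of full $A$-lattices in a $K'$-vector space takes this form in a suitable basis.

We view Drinfeld's half-space $\Omega^s$ for $K'$ as the set of $K'$-linear maps $\omega:K'^s\to\Cinf$ which remain injective on $K'^s_\infty$, up to scalars. We call $\omega$ {\em general} if its affine coordinates are algebraically independent over $K$. In that case only elements of $K'$ multiply $\omega(K'^s)$ into itself.

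\begin{Def}{\em
The {\em special subvariety} of $M^k$ defined by a datum is the image of $\prod\Omega^s$, with one factor for each block, under $\omega\mapsto(\omega(\Lambda_j))_j$. A {\em weakly special} subvariety is, up to the order of the coordinates, the product of a special subvariety and a point. Either factor may be absent.}
\end{Def}

A special subvariety is the image, under a finite morphism, of an irreducible component of a product of moduli spaces $M^s_{A'}(\CK')$. So it is closed, irreducible of dimension $\sum(s-1)$ and defined over $\bar K$, and its conjugates over $K$ are special. For $k=1$ we recover \cite[Definition 3.4]{Breuer}. A weakly special subvariety which contains a special one is itself special.

\begin{Lem}\label{density}
Let $Y$ be defined by a datum. For each block, fix a point $(\omega_1:\cdots:\omega_s)\in\Omega^s$ and an additive subgroup $D\subset K'$ which is not discrete at $\infty$. Then the points
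\[
(\omega_1+b_1\omega_s:\cdots:\omega_{s-1}+b_{s-1}\omega_s:\omega_s),\qquad b_u\in D,
\]
chosen independently in each block, have Zariski-dense image in $Y$.
\end{Lem}

\begin{Proof}
An analytic function on a polydisc is zero if it vanishes on a product of sets which accumulate at the centre. Now use the identity theorem on the smooth connected space $\prod\Omega^s$. (Translations are used in the same way in \cite[Theorem 4.2]{Breuer}.)
\end{Proof}

\subsection{The main results}\label{MainSect}

For a subvariety $X\subset M^k$, let $X^\spc$ be the union of the special subvarieties contained in $X$. A CM point of $X$ is {\em isolated} if it is a maximal special subvariety of $X$.

\begin{Thm}\label{MainOptimal}
Let $X\subset M^k$ be cut out in degree $\delta$ and defined over a finite extension $F$ of $K$. Then $X^\spc$ is a finite union of special subvarieties, and
\[
\deg_\delta(X^\spc)\leq C\,\deg_\delta(X)\,\big(\log(\delta[F:K])\big)^{5(Rk)^3},
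\]
where $C$ is computable in terms of $q$, $R$ and $k$.

If $k=1$, then the union of the special subvarieties of positive dimension satisfies the same bound with $[F:K]$ replaced by $1$, and for this $X$ may have arbitrary coefficients in $\Cinf$.
\end{Thm}

\begin{Thm}\label{MainUniform}
Let $X\subset M$ be cut out in degree $\delta$, with arbitrary coefficients in $\Cinf$. Then $X^\spc$ is a finite union of special subvarieties, and $\deg_\delta(X^\spc)\ll\delta^{20R^4}$.
\end{Thm}

Being special does not depend on the level, and CM points are dense in special subvarieties \cite[Corollary 4.3]{Breuer}. So we obtain \cite[Conjecture 3.5]{Breuer}.

\begin{Cor}
For every $A$, $r$ and $\CK$, an irreducible subvariety of $M_A^r(\CK)_{\Cinf}$ is special if and only if its CM points are Zariski-dense in it.
\end{Cor}

Let $k=1$. By (\ref{bezout}), Theorem \ref{MainOptimal} bounds the number of isolated CM points by $\delta^{r-1}$, up to the logarithmic factor. It therefore bounds their class numbers by $[F:K]\delta^{r-1}$, up to the same factor. Both powers of $\delta$ are optimal, already for $F=K$.

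\begin{Prop}\label{sharp}
For arbitrarily large $\delta$ there is a subvariety $X\subset M$, cut out in degree $\delta$ over $K$, which contains a Galois orbit of at least $c_M\delta^{r-1}$ isolated CM points. Here $c_M>0$ depends only on $M$ and $T$.
\end{Prop}

\begin{Proof}
By weak approximation there is a separable imaginary extension $E/K$ of degree $r$ in which some prime is unramified with residual degrees $1$ and $r-1$. Its Galois group is doubly transitive, so there is no field strictly between $K$ and $E$. Hence a point $x$ with CM by $E$ lies on no special subvariety other than itself and a component of $M$. The same holds for its conjugates.

The number $h=[K(x):K]$ of these conjugates tends to infinity with the conductor. For $\delta$ divisible by a suitable fixed integer, the forms of weight $\delta$ over $K$ restrict to a space of dimension at least a constant times $\delta^{r-1}$ on $\tilde M$. Take the least such $\delta$ for which this lower bound exceeds $h$. Then some form vanishes at $x$ but not on $M$. As $M$ is irreducible over $K$, its zero set $X$ contains no component of $M$.
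\end{Proof}

A subvariety of $M^k$ is special if and only if it is special in $M^R_{\Fq[T]}(1)^k$. Indeed, if the lattices $\omega(\Lambda_j)$ of an $\Fq[T]$-datum are $A$-modules for a general $\omega$, then $K\subset K'$ and the $\Lambda_j$ are $A$-modules. So it suffices to prove both theorems for the polynomial ring, and {\em from now on $A=\Fq[T]$ and $R=r$.}

\subsection{Complexity}

The {\em complexity} of a datum is the least positive integer which bounds all the $\gen(K')$ and all the $\deg a_j$. The complexity $\ell(Y)$ of a special subvariety $Y$ is the least complexity of a datum defining it.

\begin{Lem}\label{fields}
Let $K'/K$ be imaginary of degree at most $r$, and let $B\geq1$.
\begin{enumerate}
\item Suppose that $\gen(K')\leq B$. Then every ideal class of $A'$ contains an integral ideal which contains some $0\neq a\in A$ with $\deg a\ll B$. Also, $K'/K$ is generated by elements $\alpha\in A'$ with $\log|\alpha|\ll B$.
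\item Suppose that $K'/K$ is generated by a set of elements $\alpha\in A'$ with $\log|\alpha|\leq B$. Then $\gen(K')\ll B$, and the $A$-algebra generated by this set contains $aA'$ for some $0\neq a\in A$ with $\deg a\ll B$.
\end{enumerate}
\end{Lem}

\begin{Proof}
{\bf (1)} This follows from the Riemann-Roch Theorem, since the place above $\infty$ has degree at most $r$.

{\bf (2)} Let $n=[K':K]$. There is a $K$-basis of $K'$ consisting of monomials of degree less than $n$ in the generators. Let $J$ be the index of its $A$-span in $A'$, and let $q'$ be the size of the constant field of $K'$. For large $N$, the ring $A'$ has $q^{nN}q'^{\,1-\gen(K')}$ elements of absolute value at most $q^N$, and a proportion $1/J$ of them lie in the span. The span visibly contains at least $q^{nN-O(B)}$ such elements. Hence $\log J+\gen(K')\ll B$.
\end{Proof}

\begin{Prop}\label{complexity}
Let $Y\subset M^k$ be special, and let $D$ be the sum of the degrees of its conjugates over $K$. Then $\ell(Y)\ll\log(2D)$. If no coordinate is constant on $Y$, then $\ell(Y)\ll\log(2\deg Y)$.
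\end{Prop}

\begin{Proof}
We may suppose that the blocks with $s=1$ are singletons, and we treat one block at a time. Put $B=\log(2D)$ if $s=1$, and $B=\log(2\deg Y)$ otherwise. It suffices to show that $\gen(K')\ll B$ and that, in a suitable basis, each $j$ admits $0\neq a\in A$ with
\begin{equation}\label{order}
a\Mat_s(A')\Lambda_j\subset\Lambda_j,\qquad\deg a\ll B .
\end{equation}
Indeed, $\Mat_s(A')\Lambda_j=\Fb A'^s$ for a fractional ideal $\Fb$. Multiplying $\Lambda_j$ by an element of $K'^\times$ does not change $Y$, so we may take $\Fb$ as in Lemma \ref{fields}.1.

For $s=1$ both claims follow from (\ref{classnumber}). Let $s\geq2$, and suppose that the index $1$ lies in the block. Put $\Lambda_0:=A'\Lambda_1$ and $\Gamma:=\SL_{A'}(\Lambda_0)$, and let $\Gamma_j$ be the stabiliser of $\Lambda_j$ in $\Gamma$. For $i=0,1$ let $C_i\subset\BA^r$ be the closure of the set of all lattices $\omega(\Lambda_i)$. It has dimension $s$.

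Let $C$ be the closure of the set of pairs $(\omega(\Lambda_0),\omega(\Lambda_1))$. By Lemma \ref{integral} it is finite over $C_0$ and $C_1$. It is birational to $C_1$, because $\omega(\Lambda_0)=A'\omega(\Lambda_1)$ and torsion points are separable. Its degree over $C_0$ is at least $[\Gamma:\Gamma_1]$. By (\ref{mult}),
\[
[\Gamma:\Gamma_1]\deg C_0\ll\deg C_1\leq\deg Y .
\]

Every projective $A'$-module $\Lambda'$ of rank $s-1$ is a direct summand of $\Lambda_0$. Letting the complementary summand tend to infinity, we see that $C_0\cap\{g_r=0\}$ contains the coefficient vectors of all lattices $A'$-isomorphic to $\Lambda'$. These form an irreducible family of dimension $s-1$, and different isomorphism classes give different components. Thus $|\Pic(A')|\leq\deg C_0$, and $\gen(K')\ll B$ by (\ref{classnumber}).

Next fix a general $\omega$. The projection of $Y$ to the coordinates $1$ and $j$ has at most $\deg Y$ points above the class of $\omega(\Lambda_1)$. Every $\gamma\in\Gamma_1$ gives such a point, by means of $\omega(\gamma\Lambda_j)$. A homothety between two of these lattices lies in $K'$, and determinants show that it lies in $A'^\times$. So $[\Gamma_1:\Gamma_1\cap\Gamma_j]\leq q^r\deg Y$, and $\log[\Gamma:\Gamma_j]\ll B$.

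By Lemma \ref{fields}.1 there is a basis in which $a_0A'^s\subset\Lambda_0\subset A'^s$ with $\deg a_0\ll B$. For $u\neq v$ and $b\in a_0A'$, the elementary matrix $1+bE_{uv}$ lies in $\Gamma$. Hence the $b\in a_0A'$ with $bE_{uv}\Lambda_j\subset\Lambda_j$ form an $A$-submodule of index at most $[\Gamma:\Gamma_j]$. Since $E_{uu}=E_{uv}E_{vu}$, this gives (\ref{order}).
\end{Proof}

\subsection{Good primes}

A prime $\Fp$ is {\em good} for a datum if it splits in every $K'$ and divides no $a_j$.

\begin{Prop}\label{good}
Let $Y\subset M^k$ be defined by a datum of complexity at most $L$.
\begin{enumerate}
\item If $\Fp$ is good, then $Y$ is $(\Fp,\sigma_\Fp)$-stable.
\item If $c_0$ is large enough and $P\geq(c_0^kL)^3$, then there are at least $\sqrt P$ good primes with $|\Fp|\leq P$.
\end{enumerate}
\end{Prop}

\begin{Proof}
{\bf (1)} For each block, weak approximation gives a separable extension $E/K'$ of degree $s$, with one place above $\infty$, in which all primes above $\Fp$ split completely. A basis of $\CO_{E,(\Fp)}$ over $A'_{(\Fp)}$ defines a point $\omega\in\Omega^s$ with $\omega(\Lambda_j)_{(\Fp)}=\CO_{E,(\Fp)}$. By (\ref{frobenius}), the resulting point $y\in Y$ satisfies $\sigma_\Fp(y)\in T_\Fp(y)$. As the bases vary, these points are dense in $Y$, by Lemma \ref{density} with $D=A'_{(\Fp)}$.

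{\bf (2)} Take the Galois closure of the compositum of the separable parts of the fields $K'$. Its degree is at most $(r!)^k$, and its constant field extension has degree dividing $r!$. By Castelnuovo's inequality its genus is at most $c^kL$. Let $n$ be the largest multiple of $r!$ with $q^n\leq P$. The effective \v{C}ebotarev Theorem \cite[Proposition 5.16]{FJ} gives at least $P/(c^k\log P)-c^kL\sqrt P$ split primes of degree $n$. At most $kL$ primes divide some $a_j$.
\end{Proof}

\section{Subvarieties stable under Hecke correspondences}\label{Section4}

\subsection{Monodromy}

Given Drinfeld modules $\phi_i$ over an extension of $\Cinf$, we write $K_i$ for the geometric endomorphism algebra of $\phi_i$, embedded in $\bar K$ by the derivative, and $A_i$ for its ring of integers. We put $s_i:=r/[K_i:K]$. The rational Tate module $V_\Fp(\phi_i)$ is the sum, over the primes $\Fr|\Fp$ of $K_i$, of $K_{i,\Fr}$-vector spaces $V_\Fr(\phi_i)$ of dimension $s_i$.

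\begin{Prop}\label{monodromy}
Let $\phi_1,\ldots,\phi_n$ be Drinfeld $A$-modules of rank $r$ over a finitely generated extension $E$ of $\Cinf$. Suppose that over $\bar E$ they are pairwise non-isogenous, and that none is isomorphic to a module defined over $\Cinf$. Let $\CS$ be a finite set of primes. Then the image of $\Aut(\bar E/E)$ in $\prod_i\prod_{\Fr|\CS}\GL(V_\Fr(\phi_i))$ contains an open subgroup of $\prod_i\prod_{\Fr|\CS}\SL(V_\Fr(\phi_i))$.
\end{Prop}

Closely related results are due to Duan and Fang \cite{DF} for two modules, and to Binyamini, Novikov and Saettone \cite{BNS2} in rank two. We derive the form we need from the following theorems. In (a) and (b), $\psi$ is a Drinfeld module of rank $s$ in generic characteristic whose geometric endomorphism ring is its coefficient ring.
\begin{enumerate}
\item[(a)] Over a finitely generated field, the Galois image of $\psi$ is open in any finite product of the groups $\GL(V_\Fr(\psi))$ \cite[Theorem 0.1]{PinkMT}.
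\item[(b)] If $\psi$ is non-isotrivial over a finitely generated extension of $\Cinf$, then its Galois image contains an open subgroup of $\SL(V_\Fr(\psi))$ \cite[Theorem 1.1]{BP}.
\item[(c)] Let $\Gamma\subset\prod\PGL_{s_i}(F_i)$ be a compact subgroup with Zariski-dense projections, where the $F_i$ are finitely many local fields and $s_i\geq2$. Then the indices can be partitioned so that each class has a local field $F$, finite embeddings $F\to F_i$, and an $F$-group $H$ with isomorphisms $H_{F_i}\cong\PGL_{s_i}$, with the following property. The group $\Gamma$ lies in $\prod H(F)$, and the closure of its commutator subgroup is open in the corresponding product of simply connected groups \cite[Theorem 0.2]{PinkCompact}. (The isogenies occurring in that theorem are isomorphisms in type A.)
\item[(d)] Two Drinfeld modules over a finitely generated field, with the same coefficient ring and structure map, are isogenous if their rational Tate modules at one prime are isomorphic \cite{Taguchi,Tamagawa}.
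\end{enumerate}

\begin{Proofof}{Proposition \ref{monodromy}}
After isogenies and a finite extension, $\phi_i$ is a Drinfeld $A_i$-module of rank $s_i\geq2$. Choose a geometrically integral model of $E$ over a finitely generated subfield of $\Cinf$, such that everything is defined over its function field $E_0$. We apply (c) to the projective Galois image of $E_0$.

The function $\theta(h):=\tr(h)\tr(h^{-1})$ on $\GL_s$ is the adjoint trace of $\PGL_s$ plus $1$. Its differential is not identically zero, so its values on an open subgroup form a set with non-empty interior. By (a), all the embeddings $F\to F_i$ in (c) are therefore isomorphisms. We claim that all classes are singletons.

Suppose that two factors lie in one class. Denote them by $V_{\Fr_1}(\phi_1)$ and $V_{\Fr_2}(\phi_2)$, allowing $\phi_1=\phi_2$, and let $\rho_1,\rho_2$ be the Galois representations. Then $s_1=s_2=:s$, and there is a continuous isomorphism $\iota:K_{1,\Fr_1}\to K_{2,\Fr_2}$ under which $\rho_2$ is a twist of $\rho_1$ or of its dual.

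Spread out over an integral $\BF_p$-variety $U$ of dimension $u$ with function field $E_0$, which we shrink as needed. For a closed point $z$, let $\Fc_i(z)\subset A_i$ be its characteristic. We recall the standard properties of the Frobenius at $z$ \cite[\S4.12]{Goss}. Its characteristic polynomial has coefficients in $A_i$ and is independent of $\Fr$. Its eigenvalues have equal absolute values at $\infty$. Its determinant generates $\Fc_i(z)^f$, where $f$ is the degree of $z$ over $A_i/\Fc_i(z)$. So the value $\theta_i(z)$ of $\theta$ on this Frobenius lies in $K_i$ and has no pole outside $\Fc_i(z)$. We have $\theta_2(z)=\iota\theta_1(z)$.

Consider the subfield of $K_i$ generated by the $\theta_i(z)$. By (a) and the \v{C}ebotarev Theorem, its closure in $K_{i,\Fr}\times K_{i,\Fr'}$ has non-empty interior for all $\Fr\neq\Fr'$. So over this subfield all primes of $K_i$ have local degree one and lie above distinct places, and the subfield is $K_i$. Hence $\iota(K_1)=K_2$.

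Call $z$ {\em typical} if, for both $i$, the function $\theta_i(z)$ is non-constant and $f=1$. Typical points have Dirichlet density one. Indeed, the fibres of $\theta$ have Haar measure zero, and $f>1$ for only $O(p^{m(u-1/2)})$ points of degree $m$. For typical $z$, comparison of poles gives $\iota\Fc_1(z)=\Fc_2(z)$.

Let $\CC$ be the projective $\BF_p$-curve with function field $K_1$. The inclusion $K_1\subset E_0$ and the map $\iota$ define a morphism $U\to\CC\times\CC$. It sends a typical point of degree $m$ to the graph of the $p^j$-Frobenius or to its transpose, for some $0\leq j\leq m/2$. If the image of $U$ lay in no such graph, then by B\'ezout's Theorem this would happen for only $O(p^{m(u-1/2)})$ points, which contradicts density one. So $\iota(a)=a^{p^j}$ on $K_1$ for some $j\in\BZ$, and $K_2=K_1^{p^j}$. As $K_1$ and $K_2$ have the same degree over $K$, we get $j=0$. Thus $\iota$ is the identity and $\Fr_1=\Fr_2$.

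At a typical point, the eigenvalues of both Frobenius elements are integral at the characteristic, their valuations there have sum $1$, and $\theta$ has a pole. So the valuations are $(1,0,\ldots,0)$. This excludes the dual if $s\geq3$, and for $s=2$ the dual is itself a twist. Hence $\rho_2\cong\rho_1\otimes\chi$. Comparing determinants at typical points shows that $\chi^s$ takes values in the finite group $A_1^\times$. By (d), $\phi_1$ and $\phi_2$ are isogenous over a finite extension. So the two factors coincide, which proves the claim.

The Galois image of $E_0$ thus contains a product of open subgroups of the groups $\SL(V_\Fr(\phi_i))$. The Galois image of $E$ is normal in it, and has large projections by (b). So it contains, in each factor separately, the commutators of an open subgroup. These include a neighbourhood of $1$ in every root group, and hence generate an open subgroup.
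\end{Proofof}

\subsection{Counting boundary divisors}

\begin{Thm}\label{criterion}
Let $Z\subset M^k$ be irreducible. Let $\CS$ be a finite set of primes such that, for each $\Fp\in\CS$, the variety $Z$ is $(\Fp,\sigma)$-stable for some $\sigma\in\Aut(\Cinf/K)$. If $2^{|\CS|}>r\deg Z$, then $Z$ is weakly special.
\end{Thm}

Steps 2 and 3 below adapt the geometric criteria of \cite{KY,Hubschmid}. Step 1 supplies the unbounded element which those criteria assume.

\medskip
\begin{Proof}
Let $g=(g^1,\ldots,g^k)$ be the generic point of $\tilde Z$, let $\BL$ be an algebraic closure of $\Cinf(g)$, and let $\phi_1,\ldots,\phi_k$ be the corresponding Drinfeld modules. For $\Fp\in\CS$, some $g^H$ is a generic point of $\tilde Z^\sigma$. So $\sigma$ extends to an automorphism $\gamma_\Fp$ of $\BL$ with $\gamma_\Fp(g)=g^H$. Let $G$ be the group generated by the $\gamma_\Fp$ and $\Delta:=\Aut(\BL/\Cinf(g))$.

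For $\gamma\in G$ there is a unique quasi-isogeny $\phi_i^\gamma\to\phi_i$ with derivative $1$. Composing it with the action of $\gamma$ on torsion points, we get a representation $\rho_i$ of $G$ on the rational ad\`elic Tate module of $\phi_i$. It preserves the integral Tate module outside $\CS$. The group $G$ preserves $K_i$, and $\rho_i(\gamma)$ is semilinear with respect to $\gamma|_{K_i}$.

\medskip
{\bf Step 1.} {\em If the $i$th coordinate is not constant on $Z$, then some $\gamma\in G$ fixes $K_i$ pointwise and has eigenvalues of different valuations on some $V_\Fr(\phi_i)$ with $\Fr|\CS$.}

Let $\CB$ be the integral closure of $\Cinf[g]$ in $\BL$. By Lemma \ref{integral}, $G$ preserves $\CB$. The relation $u_H\phi_T=(\phi/H)_Tu_H$ shows that $\phi_i$ and $\phi_i/H$ have the same rank modulo any prime of $\CB$. Hence $G$ permutes the set $\CV$ of primes of $\CB$ which are minimal above $g^i_r$. The $\Delta$-orbits in $\CV$ correspond to the components of the hyperplane section $g^i_r=0$ on the normalisation of the closure of $\tilde Z$. There are at most $\deg Z$ of them.

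Since $M$ is affine, the closure of the $i$th projection of $Z$ in weighted projective space meets the boundary. So the closure of $\tilde Z$ has a point with $g^i_r=0$ and $g^i\neq0$. We may therefore choose $\FP\in\CV$ modulo which $\phi_i$ has rank $r_1$, with $0<r_1<r$. Let $G_1\subset G$ consist of the elements which stabilise $\FP$ and fix $K_i$ pointwise. A double coset $\Delta\gamma G_1$ is determined by $\Delta\gamma\FP$ and $\gamma|_{K_i}$, so there are at most $r\deg Z$ double cosets.

Consider the homomorphism
\[
v:G\longrightarrow\BZ^\CS,\qquad\gamma\longmapsto\big({\rm ord}_\Fp\det\nolimits_{K_\Fp}(\rho_i(\gamma)\,|\,V_\Fp(\phi_i))\big)_{\Fp\in\CS}.
\]
It vanishes on $\Delta$, and the $-v(\gamma_\Fp)$ are the standard basis vectors. Hence
\begin{equation}\label{index}
[\BZ^\CS:v(G_1)]\leq r\deg Z<2^{|\CS|}.
\end{equation}

The torsion points of $\phi_i$ lying in the local ring $\CB_\FP$ form a submodule. Reducing the factorisation $\phi_{i,a}(X)=aX\prod(1-X/\lambda)$, we see that it maps isomorphically to the torsion of $\phi_i$ modulo $\FP$. Let $W_\Fp\subset V_\Fp(\phi_i)$ be its rational Tate module. Isogenies between the $\phi_i^\gamma$ with derivative in $\Cinf$ have coefficients in $\CB$, so $W_\Fp$ is stable under $K_i$ and $G_1$. The reduction is a Drinfeld module in generic characteristic on which an order of $K_i$ acts, so $W_\Fp$ is free over $K_i\otimes K_\Fp$. It thus meets every $V_\Fr(\phi_i)$ in a subspace of relative dimension $r_1/r$.

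Suppose that every $\gamma\in G_1$ has eigenvalues of a single valuation on each $V_\Fr(\phi_i)$. Then the determinant of $\gamma$ on $W_\Fp$ has valuation $(r_1/r)v(\gamma)_\Fp$, which must be an integer. So $v(G_1)\subset m\BZ^\CS$ with $m=r/\gcd(r,r_1)\geq2$. This contradicts (\ref{index}).

\medskip
{\bf Step 2.} Let $I$ be a set of representatives for the isogeny classes among the non-constant $\phi_j$. For $j$ in the class of $i\in I$, write $\phi_j\cong\phi_i/H_j$, and let $L_j$ be the corresponding lattice in the ad\`elic Tate module of $\phi_i$. Let $\CS'\supset\CS$ be a finite set which contains the supports of all $H_j$. Let $G_0$ be the normal subgroup of $G$ acting trivially on $\Cinf$.

Fix $i\in I$, and take $\gamma$ and $\Fr=\Fr_i$ from Step 1. Consider the elements of $G_0$ which act trivially on all the spaces $V_{\Fr'}(\phi_{i'})$, for $i'\in I$ and $\Fr'|\CS'$, other than $V:=V_\Fr(\phi_i)$. Let $\CN$ be the group of those elements of $\SL(V)$ which they induce. It is open by Proposition \ref{monodromy}, and it is normalised by $\rho_i(\gamma)$.

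Write $V=V'\oplus V''$, where $V'$ belongs to the eigenvalues of $\gamma$ of least valuation and $V''$ to the others. Let $h$ lie in the unipotent radical of the stabiliser of $V'$ or of $V''$. The conjugates of $h$ by either the positive or the negative powers of $\gamma$ tend to $1$, so $h\in\CN$. These two unipotent radicals generate $\SL(V)$. Hence $\CN=\SL(V)$.

\medskip
{\bf Step 3.} An element $\gamma\in G_0$ preserves $Z(\BL)$, and $\phi_j^\gamma$ is isomorphic to the module attached to the lattice $\rho_i(\gamma)L_j$. By Step 2, we therefore stay in $Z$ when we replace each $L_j$ by $h_iL_j$, for arbitrary $h_i\in\SL(V_{\Fr_i}(\phi_i))$, and keep the constant coordinates.

Choose a $\Cinf$-algebra homomorphism $\CB\to\Cinf$ which kills no $g_r^j$. It is bijective on torsion points and compatible with endomorphisms, so the same statement holds for the resulting point $z\in Z(\Cinf)$. The coordinates of $z$ in the class of $i$ are represented by lattices $\omega(\Lambda_j)$ with $\Lambda_j\subset K_i^{s_i}$. These lattices and the constant coordinates define a weakly special subvariety $Y$ of dimension $\sum_{i\in I}(s_i-1)$.

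Choose a non-zero ideal $\Fa\subset A_i$ with $\Fa\Mat_{s_i}(A_i)\Lambda_j\subset\Lambda_j$ for all $j$ in the class, and put $D:=\bigcup_n\Fa\Fr_i^{-n}$. This group is not discrete at $\infty$. A triangular unipotent matrix with off-diagonal entries in $D$ changes the $\Lambda_j$ only through its component at $\Fr_i$. So $Z$ contains all the points of Lemma \ref{density}, and $Y\subset Z$. On the other hand, $\phi_i$ is isogenous to a Drinfeld $A_i$-module of rank $s_i$, so $\dim Z\leq\sum_{i\in I}(s_i-1)$. Hence $Z=Y$.
\end{Proof}

\section{Auxiliary hypersurfaces}\label{Section5}

\subsection{Hilbert functions}

For a subvariety $Z\subset\BA^N$, let $H_Z(\nu)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $\nu$. If $Z$ has pure dimension $d$, then Chardin's bound \cite{Chardin} reads
\begin{equation}\label{chardin}
H_Z(\nu)\leq\deg(Z)\binom{\nu+d}{d}.
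\end{equation}
We say that $Z$ has {\em type $\delta$} if it is a union of irreducible components of the zero set of some polynomials of degree at most $\delta$. The next lemma is a variant of the lower bound of Chardin and Philippon \cite{CP}. In characteristic $p$ it has a short proof.

\begin{Lem}\label{lower}
Let $Z,Z'\subset\BA^N$ have pure dimension $d$ and type $\delta$, and no common component. We allow $Z'=\emptyset$. Then for $\nu\geq m:=3N\delta$ we have
\[
H_{Z\cup Z'}(\nu)\geq(\deg Z+\deg Z')\binom{\nu-m+d}{d}.
\]
\end{Lem}

\begin{Proof}
Let $\Sigma$ be a finite set of isolated zeros of an ideal $\Fa$ generated in degree at most $\delta$. We first show that any function $y\mapsto b_y$ on $\Sigma$ is given by a polynomial of degree at most $N\delta$.

Let $\CO$ be the product of the local rings of $\BA^N$ at the points of $\Sigma$. The space $\CO/\Fa\CO$ is spanned by the polynomials of degree at most some $n$, so $\CO/\Fa^j\CO$ is spanned by those of degree at most $n+j\delta$. Let $Q>n$ be a power of $p$, and let $\Fm_y^{[Q]}$ be the ideal generated by the $(x_i-y_i)^Q$. It contains $\Fa^{NQ}$. So there is a polynomial $f$ of degree at most $n+NQ\delta$ with $f\equiv b_y^Q\bmod\Fm_y^{[Q]}$ for all $y$. Write $f=\sum_\alpha x^\alpha f_\alpha^Q$, with $0\leq\alpha_i<Q$. The map $f\mapsto f_0$ is additive and satisfies $(h^Qf)_0=hf_0$. Hence $f_0(y)=b_y$, and $\deg f_0\leq N\delta$.

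Now choose a general linear projection $\BA^N\to\BA^d$. It is finite and generically \'etale on $Z\cup Z'$. A general fibre meets $Z$ and $Z'$ in disjoint sets $\Sigma$ and $\Sigma'$, of sizes $\deg Z$ and $\deg Z'$, and the above applies to each. Given $y\in\Sigma$, take $l$ of degree one which vanishes at $y$ and nowhere on $\Sigma'$, and let $h$ interpolate $1/l$ on $\Sigma'$. Then $1-lh$ equals $1$ at $y$ and vanishes on $\Sigma'$. It follows that the characteristic function of each point of $\Sigma\cup\Sigma'$ is given by a polynomial of degree at most $2N\delta+1\leq m$. These polynomials form a basis of the functions on one \'etale fibre. So on $Z\cup Z'$ they are linearly independent over the coordinate ring of $\BA^d$, and the bound follows.
\end{Proof}

\begin{Lem}\label{interpolation}
Let $Z\subset\BA^N$ be irreducible of dimension $d\geq1$.
\begin{enumerate}
\item Let $Z'\not\supset Z$ have pure dimension $d$, and suppose that $Z$ and $Z'$ have type $\delta$. Then some polynomial of degree at most $3N^2\delta\,(2+\deg Z'/\deg Z)$ vanishes on $Z'$ but not on $Z$.
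\item Let $\mu\geq1$ be an integer. There is an irreducible $W\supset Z$ of type $(6N)^N\mu$, with
\[
\deg(W)\,\mu^{\dim W-d}\leq2^N\deg Z,
\]
such that every polynomial of degree at most $\mu$ which vanishes on $Z$ vanishes on $W$. If $Z$ is stable under a torus acting linearly, then so is $W$.
\end{enumerate}
\end{Lem}

\begin{Proof}
{\bf (1)} We have $\binom{\nu-m+d}{d}>(1-dm/\nu)\binom{\nu+d}{d}$. So Lemma \ref{lower} and (\ref{chardin}) give $H_{Z\cup Z'}(\nu)>H_{Z'}(\nu)$ as soon as $\nu\geq dm(1+\deg Z'/\deg Z)$.

{\bf (2)} Put $\mu_i=(6N)^i\mu$, and let $V_i$ be the zero set of all polynomials of degree at most $\mu_i$ which vanish on $Z$. Choose components $W_i$ of $V_i$ with $Z\subset W_{N+1}\subset\cdots\subset W_0$. For some $i\leq N$ we have $W_i=W_{i+1}=:W$. This variety has type $\mu_i$ and inherits any linear torus action. Put $m=3N\mu_i$, so that $2m=\mu_{i+1}$, and let $d'=\dim W$. Then
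\[
\deg(W)\binom{m+d'}{d'}\leq H_W(2m)=H_Z(2m)\leq2^d\deg(Z)\binom{m+d}{d}.
\]
The quotient of the two binomial coefficients is at least $(m/N)^{d'-d}\geq\mu^{d'-d}$.
\end{Proof}

\subsection{Intersections with Hecke images}

We apply these notions to subvarieties of $M^k$ through the closures of their cones. By a {\em form} we mean a polynomial which is weighted homogeneous in each of the $k$ groups of variables.

\begin{Prop}\label{hypersurface}
Let $Z\subset M^k$ be irreducible of type $\delta$, and not $(\Fp,\sigma)$-stable. Then there is a form of degree at most $c^kt_\Fp^3\delta$ which does not vanish identically on $Z$, but vanishes at every point $y$ for which $T_\Fp(y)$ meets $Z^\sigma$.
\end{Prop}

\begin{Proof}
Let $\CT\subset\tilde M^k\times\tilde M^k$ be the set of pairs $(g,g^H)$, with projections $\pi_1$ and $\pi_2$. It is defined by the equations $\prod_Hl(g'-g^H)=0$, for $l$ linear. As in (\ref{norm}), these have degree at most $q^rt_\Fp$. By \S\ref{HeckeSect}, all components of $\pi_1^{-1}(\tilde Z)$ and of $Z':=\pi_2^{-1}(\tilde Z^\sigma)$ have the dimension of $\tilde Z$. Since the $\pi_i$ are finite, both varieties have type $q^rt_\Fp\delta$. They have no common component, because $Z$ is not stable.

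Let $Z_1$ be a component of $\pi_1^{-1}(\tilde Z)$. The projections remain finite on closures by Lemma \ref{integral}, so (\ref{mult}) gives
\[
\deg Z'\leq q^{r^2k}t_\Fp\,e(\tilde Z)\leq q^{r^2k}t_\Fp\deg Z_1 .
\]
Apply Lemma \ref{interpolation}.1 to each $Z_1$, and take a general linear combination of the results. We obtain a polynomial $\Phi(g,g')$ of degree at most $c^kt_\Fp^2\delta$ which vanishes on $Z'$ and on no $Z_1$. Its norm (\ref{norm}) has the required degree and vanishing properties. So does one of the homogeneous components of the norm, since the sets concerned are cones.
\end{Proof}

\section{Proof of the main results}\label{Section6}

\subsection{Counting stable subvarieties}

\begin{Prop}\label{count}
Let $X\subset M^k$ be cut out in degree $\delta$, and let $P\geq(c_0^k\log\delta)^3$ be an integer, where $c_0$ is large enough. For each prime with $|\Fp|\leq P$, let $\sigma'_\Fp\in\Aut(\Cinf/K)$ be arbitrary. Let $\CY$ be a set of maximal weakly special subvarieties of $X$, each of which is $(\Fp,\sigma'_\Fp)$-stable for at least $\sqrt P$ of these primes. Then
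\[
\sum_{Y\in\CY}\deg_\delta(Y)\leq P^{3(rk)^3/2}\deg_\delta(X).
\]
\end{Prop}

\begin{Proof}
Put $N=rk$, $n=(r-1)k$ and $\lambda=P^{3N}$, and let $\nu_d:=\lambda^{n+1-d}\delta$ for $1\leq d\leq n+1$. Define the {\em cost} of an irreducible subvariety $Z$ of dimension $d$ to be the positive integer $\deg(Z)\nu_1\cdots\nu_d$.

Consider the finite families of irreducible subvarieties of $X$ such that every $Y\in\CY$ lies in some member, and choose one of least total cost. The components of $X$ form such a family, so this cost is at most $\lambda^{N^2/2}\deg_\delta(X)$. It suffices to show that all members are weakly special, since every $Y\in\CY$ is then a member.

Suppose that a member $Z$ is not weakly special, so $d=\dim Z\geq1$. Apply Lemma \ref{interpolation}.2 with $\mu=2^{N+1}\nu_{d+1}$. The resulting variety $W$ lies in $X$, because $\mu\geq\delta$. If $W\neq Z$, then $W$ costs at most half as much as $Z$, which contradicts minimality. So $Z$ has type $(6N)^N\mu$.

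By (\ref{bezout}) we have $\deg Z\leq\lambda^{N^2/2}\delta^N$, and so $\log(r\deg Z)<\sqrt P$ if $c_0$ is large. By Theorem \ref{criterion}, $Z$ is $(\Fp,\sigma'_\Fp)$-stable for fewer than $\sqrt P$ primes. Let $f$ be the product of the forms given by Proposition \ref{hypersurface} for all the remaining primes with $|\Fp|\leq P$. It does not vanish identically on $Z$. Every $Y\in\CY$ contained in $Z$ is stable at one of these remaining primes, so $f$ vanishes on $Y$. Moreover, for large $c_0$,
\[
\deg f\leq2P\cdot c^k(2P^{r-1})^{3k}\cdot(6N)^N2^{N+1}\nu_{d+1}<\lambda\nu_{d+1}=\nu_d .
\]
By B\'ezout's Theorem, replacing $Z$ by the components of $Z\cap\{f=0\}$ lowers the total cost. This is a contradiction.
\end{Proof}

Together with Proposition \ref{good}, this gives a bound which is valid for arbitrary coefficients.

\begin{Cor}\label{bounded}
Let $X\subset M^k$ be cut out in degree $\delta$, and let $L\geq\log\delta$. The maximal special subvarieties $Y\subset X$ with $\ell(Y)\leq L$ satisfy
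\[
\sum_Y\deg_\delta(Y)\leq(c^kL)^{5(rk)^3}\deg_\delta(X).
\]
\end{Cor}

\subsection{The optimal exponent}

\begin{Proofof}{Theorem \ref{MainOptimal}}
Let $Y$ be a maximal special subvariety of $X$, and let $D$ be the sum of the degrees of its conjugates over $K$. By Proposition \ref{complexity}, all these conjugates have complexity $\ll\log(2D)$. The conjugates over $F$ are maximal special subvarieties of $X$. So Corollary \ref{bounded} and (\ref{bezout}) give
\[
D\leq[F:K]\,\delta^{rk}\big(c^k\log(D\delta)\big)^{5(rk)^3}.
\]
Taking logarithms, and absorbing the term $k^3\log\log(D\delta)$, we obtain
\begin{equation}\label{effective}
\ell(Y)\ll\log(2D)\ll k^4+k\log\delta+\log[F:K].
\end{equation}
The implied constants do not depend on $k$. A second application of Corollary \ref{bounded} proves the first assertion.

If $k=1$ and $\dim Y>0$, then Proposition \ref{complexity} allows us to argue with $Y$ alone and $D=\deg Y$. This gives $\ell(Y)\ll\log\delta$ for any $X$, and the second assertion follows.
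\end{Proofof}

\subsection{Arbitrary coefficients}

\begin{Proofof}{Theorem \ref{MainUniform}}
By Theorem \ref{MainOptimal}, it remains to bound the size of a finite set $\Sigma$ of isolated CM points of $X$.

Put $w_0=\prod_{i=1}^r(q^i-1)$ and $w=w_0q^r\delta$. Let $\CF$ be the space of forms of weight $w$, whose dimension is $m\ll\delta^{r-1}$. Raise the homogeneous components of the equations of $X$ to the power $w_0$, and multiply them by powers of $g_r$. This shows that $X$ is the zero set of a subspace of $\CF$.

Define the {\em rank} of a tuple of points of $M$ to be the rank of their evaluation functionals on $\CF$. If adjoining $y$ to a tuple of points of $X$ does not increase its rank, then $y\in X$. The {\em dependent} $k$-tuples, those of rank less than $k$, form a subvariety of $M^k$ cut out in degree $kw$ over $K$. By (\ref{effective}) there is a number $B$, with $\log w\leq B\ll\delta^{4(r-1)}$, which has the following property.
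\begin{itemize}
\item[$(*)$] For $k\leq m+1$, every dependent $k$-tuple of CM points lies on a special subvariety of complexity at most $B$ which consists of dependent tuples.
\end{itemize}
Call two lattices {\em $b$-close} if some $0\neq a\in A$ of degree at most $b$ multiplies each into the other. In a datum of complexity at most $B$, two lattices of one block are $2B$-close.

\medskip
{\bf Step 1: Clusters.} Let $I\subset\Sigma$ be a maximal independent subset, so that $|I|\leq m$. For $x\in\Sigma\smallsetminus I$, apply $(*)$ to the tuple $(I,x)$. If $x$ formed a block by itself with $s\geq2$, there would be a special subvariety $Y\ni x$ of positive dimension such that $(I,y)$ is dependent for all $y\in Y$. Then $Y\subset X$, which is impossible. So either $\ell(x)\leq B$, or $x$ and some point of $I$ are represented by $2B$-close lattices.

By Corollary \ref{bounded} there are $\ll\delta^{r-1}B^{5r^3}$ points of the first kind. The other points of $\Sigma$ fall into at most $m$ {\em clusters}, where a cluster consists of points $x_1,\ldots,x_n$ represented by lattices $\Lambda_j$ which are $2B$-close to one lattice $\Lambda$. We will show that $n\ll\delta^{r-1}B^{5r^3}$. This gives
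\[
|\Sigma|\ll m\,\delta^{r-1}B^{5r^3}\ll\delta^{20r^4},
\]
as required.

\medskip
{\bf Step 2: Deforming a cluster.} Let $K''$ be the field generated over $K$ by the endomorphisms $\alpha$ of $\Lambda$ with $\log|\alpha|\leq c_1B$, where $c_1$ is a large constant. By Lemma \ref{fields}.2 we have $\gen(K'')\ll B$, and $aA''\Lambda\subset\Lambda$ for some $a\neq0$ of degree $\ll B$. Choose a $K''$-basis of $V:=K\Lambda$ adapted to $A''\Lambda$ by means of Lemma \ref{fields}.1. Suitable multiples of the $\Lambda_j$ then form a datum with one block and complexity $\ll B$. It defines a special subvariety $S\subset M^n$ through $\mathbf x:=(x_1,\ldots,x_n)$.

Let $\varrho\leq m$ be the rank of $\mathbf x$. We claim that all points of $S$ have rank at most $\varrho$. Let $J$ be a set of $\varrho+1$ indices, and let $S_J$ be the special subvariety through $(x_j)_{j\in J}$ given by $(*)$. It suffices to show that $S$ projects into $S_J$.

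Consider a block of $S_J$, with field $K'$ and lattices $\Lambda'_j$. There are a map $\omega'$ and scalars $\beta_j$ with $\omega'(\Lambda'_j)=\beta_j\Lambda_j$, and we may assume that one of the $\beta_j$ is $1$. By Lemma \ref{fields}.1, $K'$ is generated by integral elements $\alpha$ with $\log|\alpha|\ll B$. Each becomes an endomorphism of $\Lambda$ after multiplication by an element of $A$ of degree $\ll B$. Also, $\beta_j\Lambda$ is $6B$-close to $\Lambda$. So $a\beta_j$ and $a/\beta_j$ are endomorphisms of $\Lambda$ for some $a\neq0$ of degree at most $6B$, and in particular $|a\beta_j|\leq|a|^2$. None of these bounds involves $c_1$. For large $c_1$ we conclude that $K'\subset K''$ and $\beta_j\in K''$.

Now let a point of $S$ be given by a $K''$-linear map $\omega:V\to\Cinf$. Then $\omega\omega'$ is $K'$-linear, and $\omega\omega'(\Lambda'_j)=\beta_j\,\omega(\Lambda_j)$. This holds for every block, so the point projects into $S_J$. The claim follows.

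\medskip
{\bf Step 3: Counting at the generic point.} Let $\xi=(\xi_1,\ldots,\xi_n)\in S(\Cinf)$ be generic over $\bar K$. The $\xi_j$ are distinct, because $\xi$ specialises to $\mathbf x$. Let $X'\subset M$ be the zero set of all forms in $\CF$ which vanish at every $\xi_j$.

Suppose that $\xi_j\in Y\subset X'$, with $Y$ special of positive dimension. For $y\in Y(\bar K)$ the tuple $(\xi,y)$ has rank at most $\varrho$. By specialisation so has $(\mathbf x,y)$, and hence $y\in X$. Specialisation also gives $x_j\in Y$, so $x_j$ is not isolated in $X$. This contradiction shows that each $\xi_j$ is a maximal weakly special subvariety of $X'$.

For a prime $\Fp$, let $J_\Fp$ be the set of $j$ such that $\Fp$ is good for the restriction of the datum of $S$ to $\{j\}$. Then $\Fp$ is good for its restriction to $J_\Fp$. By Proposition \ref{good}.1, some $T_\Fp$-image of $(\xi_j)_{j\in J_\Fp}$ lies on the $\sigma_\Fp$-conjugate of the corresponding projection of $S$. Comparing transcendence degrees, we see that it is generic there. So $\sigma_\Fp|_{\bar K}$ extends to an automorphism $\sigma'_\Fp$ of $\Cinf$ with
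\[
\sigma'_\Fp(\xi_j)\in T_\Fp(\xi_j)\qquad\text{for all }j\in J_\Fp .
\]
Take $P=\lceil(cB)^3\rceil$. By Proposition \ref{good}.2 with $k=1$, each $j$ lies in $J_\Fp$ for at least $\sqrt P$ primes with $|\Fp|\leq P$. Proposition \ref{count}, applied to $X'$, now gives
\[
n\leq P^{3r^3/2}w^{r-1}\ll\delta^{r-1}B^{5r^3}.
\]
\end{Proofof}

\begin{Rem}{\em
In view of Proposition \ref{sharp}, the best possible statement would be $\deg_\delta(X^\spc)\ll\deg_\delta(X)$ for all $X\subset M$ cut out in degree $\delta$. We have not been able to prove or disprove it. Our method loses a power of the norms of the good primes, and a CM field of large genus may have no small split prime.}
\end{Rem}

{\small
\begin{thebibliography}{99}
\bibitem{AV} F. Amoroso and E. Viada, Small points on rational subvarieties of tori, {\em Comment. Math. Helv.} {\bf 87} (2012), 355--383.
\bibitem{BNS1} G. Binyamini, D. Novikov and F. M. Saettone, The Pila-Zannier strategy for Drinfeld modules and Drinfeld modular curves, arXiv:2607.19952.
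\bibitem{BNS2} G. Binyamini, D. Novikov and F. M. Saettone, Ax-Schanuel for the Drinfeld $j$-function, arXiv:2609.37595.
\bibitem{Breuer} F. Breuer, Special subvarieties of Drinfeld modular varieties, {\em J. reine angew. Math.} {\bf 668} (2012), 35--57. Numbering follows arXiv:math/0503452.
\bibitem{BreuerTrans} F. Breuer, CM points on products of Drinfeld modular curves, {\em Trans. Amer. Math. Soc.} {\bf 359} (2007), 1351--1374.
\bibitem{BP} F. Breuer and R. Pink, Monodromy groups associated to non-isotrivial Drinfeld modules in generic characteristic, in {\em Number fields and function fields -- two parallel worlds}, Progr. Math. {\bf 239}, Birkh\"auser, 2005, 61--69.
\bibitem{Chardin} M. Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, {\em Bull. Soc. Math. France} {\bf 117} (1989), 305--318.
\bibitem{CP} M. Chardin and P. Philippon, R\'egularit\'e et interpolation, {\em J. Algebraic Geom.} {\bf 8} (1999), 471--481.
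\bibitem{Drinfeld} V. G. Drinfeld, Elliptic modules, {\em Math. USSR Sbornik} {\bf 23} (1974), 561--592.
\bibitem{DF} L. Duan and J. Fang, Galois representation of the product of two Drinfeld modules of generic characteristic, with an appendix by X. Li, arXiv:2603.27710.
\bibitem{EY} B. Edixhoven and A. Yafaev, Subvarieties of Shimura varieties, {\em Ann. of Math.} {\bf 157} (2003), 621--645.
\bibitem{Fowler} G. Fowler, A uniform effective Andr\'e-Oort result, arXiv:2609.18934.
\bibitem{FJ} M. Fried and M. Jarden, {\em Field Arithmetic}, Springer, 1986.
\bibitem{Goss} D. Goss, {\em Basic Structures of Function Field Arithmetic}, Springer, 1996.
\bibitem{Hayes} D. Hayes, Explicit class field theory in global function fields, in {\em Studies in algebra and number theory}, Academic Press, 1979, 173--217.
\bibitem{Hubschmid} P. Hubschmid, The Andr\'e-Oort conjecture for Drinfeld modular varieties, {\em Compos. Math.} {\bf 149} (2013), 507--567.
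\bibitem{KY} B. Klingler and A. Yafaev, The Andr\'e-Oort conjecture, {\em Ann. of Math.} {\bf 180} (2014), 867--925.
\bibitem{Martinez} C. Mart\'{\i}nez, The number of maximal torsion cosets in subvarieties of tori, {\em J. reine angew. Math.} {\bf 755} (2019), 103--126.
\bibitem{PST} J. Pila, A. Shankar and J. Tsimerman, Canonical heights on Shimura varieties and the Andr\'e-Oort conjecture, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.
\bibitem{PinkMT} R. Pink, The Mumford-Tate conjecture for Drinfeld-modules, {\em Publ. Res. Inst. Math. Sci.} {\bf 33} (1997), 393--425.
\bibitem{PinkCompact} R. Pink, Compact subgroups of linear algebraic groups, {\em J. Algebra} {\bf 206} (1998), 438--504.
\bibitem{Scanlon} T. Scanlon, Automatic uniformity, {\em Int. Math. Res. Not.} 2004, no. 62, 3317--3326.
\bibitem{Taguchi} Y. Taguchi, The Tate conjecture for $t$-motives, {\em Proc. Amer. Math. Soc.} {\bf 123} (1995), 3285--3287.
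\bibitem{Tamagawa} A. Tamagawa, The Tate conjecture and the semisimplicity conjecture for $t$-modules, {\em RIMS K\^oky\^uroku} {\bf 925} (1995), 89--94.
\end{thebibliography}
}

\end{document}
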